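\documentclass{amsart}
\usepackage{amssymb,enumerate}
\newcounter{intro}
\renewcommand{\theintro}{\Alph{intro}}
\newtheorem{theo}[intro]{Theorem}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb{R}}
\newcommand{\bS}{\mathbb{S}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\ve}{\varepsilon}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\scal}{Scal}
\DeclareMathOperator{\ric}{Ricci}

\begin{document}
\title{Optimal Sobolev inequalities, entropy and scalar curvature}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that, on an arbitrary space, the Sobolev inequality with the Euclidean constant for one exponent implies the same for every larger exponent. We also prove that the optimal logarithmic Sobolev inequality implies the optimal $L^2$ Sobolev inequality. This gives the sharp bound $Y([g])\ge e^{2\nu(g)/n}Y(\bS^n)$ between the Yamabe constant and Perelman's entropy. We then show that the rigidity theorem of M.~Ledoux for the $L^p$ Sobolev inequality remains true under nonnegative scalar curvature if and only if $p<2$, and we describe all the examples for $p=2$.
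\end{abstract}
\maketitle

\section{Introduction}

This paper concerns the Euclidean Sobolev inequality, with its best constant, on spaces that are not Euclidean. For $1\le p<n$, write $p^*=np/(n-p)$ and $p'=p/(p-1)$, and let $K(n,p)$ be the best Sobolev constant of $\R^n$. A connected Riemannian manifold $(M^n,g)$ is said to satisfy $(S_p)$ if
\[
\forall f\in C_0^\infty(M),\qquad \|f\|_{p^*}\le K(n,p)\,\|df\|_p .
\]
No $n$-manifold admits a smaller constant. The value of $K(n,p)$ is known (\cite{Bliss}, \cite{Au1}, \cite{Tal}). It is continuous in $p$ and smooth for $p>1$, and for $p>1$ it is attained by
\begin{equation}\label{bubble}
U(r)=(1+r^{p'})^{-\frac{n-p}{p}},\qquad r=|x|.
\end{equation}
Our starting point is the following result of M.~Ledoux \cite{Led}.

\begin{thm}\label{ledoux}
A complete manifold with $\ric\ge0$ which satisfies $(S_p)$ for some $p\in[1,n)$ is isometric to $\R^n$.
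\end{thm}

G.~Carron \cite{Car} shortened the proof and began the study of the same question under the hypothesis $\scal\ge0$. We shall find exactly the exponents for which Theorem \ref{ledoux} survives. For this we need to compare optimal inequalities with one another, without any curvature assumption.

When $\ric\ge0$ the exponent plays no role: the ratio of the best constant to $K(n,p)$ depends only on the asymptotic volume (\cite{Bre}, \cite{BK}). In general, it is classical that the Sobolev inequality for $p$ implies the one for $q>p$, and that for $p=2$ it is equivalent to a logarithmic inequality (see \cite{BCLS}). These arguments lose a constant factor, except when one starts from $p=1$ and can symmetrize. Our first two theorems remove this loss. We have not found either of them in the literature.

In the first, $X$ is a metric space with a Borel measure that is finite on compact sets, and $|df|$ is the local Lipschitz constant. The number $n>1$ need not be an integer. In that case $K(n,p)$ is the best constant on the half-line with the measure $n\omega_nr^{n-1}dr$, where $\omega_n=\pi^{n/2}/\Gamma(1+n/2)$.

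\begin{theo}\label{A}
Let $1\le p<q<n$ and $\theta>0$. If
\[
\|f\|_{p^*}\le\theta K(n,p)\,\|df\|_p
\]
for all compactly supported Lipschitz functions $f$ on $X$, then for all such $f$
\[
\|f\|_{q^*}\le\theta K(n,q)\,\|df\|_q .
\]
In particular, $(S_p)$ implies $(S_q)$ on every Riemannian manifold.
\end{theo}

The proof differentiates the best constant with respect to $p$. The derivative is a relative entropy, and we show that it is extremal in the Euclidean case. One ingredient is borrowed from \cite{BL} and \cite{Led}: testing on a family modelled on the Euclidean extremals produces a differential inequality. We build this family from a minimizer instead of a distance function.

Now let $n\ge3$ and $a_n=\frac{n-2}{4(n-1)}$. For a continuous function $V$ on $M$, put $\cF(f)=\int_M(4|df|^2+Vf^2)$ and
\[
\nu(g,V)=\inf\Big\{\tau\cF(f)-\int_Mf^2\log f^2-\frac n2\log(4\pi\tau)-n\Big\},
\]
where $\tau>0$, $f\in C_0^\infty(M)$ and $\|f\|_2=1$. The condition $\nu(g,0)\ge0$ is the optimal Euclidean logarithmic Sobolev inequality, and $\nu(g)=\nu(g,\scal_g)$ is Perelman's entropy \cite{Per}. We normalize the Yamabe constant by
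\[
Y([g])=\inf_{f\in C_0^\infty(M)}\frac{\int_M(|df|^2+a_n\scal_gf^2)}{\|f\|_{2^*}^2},
\]
so that $Y([g])\le Y(\bS^n)=K(n,2)^{-2}$.

\begin{theo}\label{B}
If $\nu(g,V)>-\infty$, then
\[
\forall u\in C_0^\infty(M),\qquad
\int_M\big(|du|^2+a_nVu^2\big)\ge e^{\frac2n\nu(g,V)}K(n,2)^{-2}\,\|u\|_{2^*}^2 .
\]
In particular, the optimal logarithmic Sobolev inequality implies $(S_2)$, and
\begin{equation}\label{Ynu}
Y([g])\ge e^{\frac2n\nu(g)}\,Y(\bS^n)\qquad\text{whenever }\nu(g)>-\infty .
\end{equation}
If $M$ is closed and $\nu(g)>-\infty$, then $\nu(g)$ is both the infimum and the limit, as $k\to\infty$, of
\[
\frac{n+k}{2}\,\log\frac{Y(M\times\R^k)}{Y(\bS^{n+k})}.
\]
\end{theo}

Jensen's inequality bounds the entropy from below by a Sobolev constant. In the direction of Theorem \ref{B}, estimates with non-optimal constants are a standard tool in Ricci flow (\cite{Zh}, \cite{Ye}, \cite{LW}). The idea of viewing the logarithmic inequality as an infinite dimensional Sobolev inequality is not new either: see \cite{BP}, and J.~Case's interpolation between $Y$ and $\nu$ in \cite{Case}. What is new here is the sharp inequality in each fixed dimension.

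Here are two consequences. Since $\nu$ is nondecreasing along a Ricci flow on a closed manifold, $Y([g(t)])\ge e^{2\nu(g(0))/n}Y(\bS^n)$ for all $t$, provided $\nu(g(0))>-\infty$. Since $\nu(\bS^2)=\log(2/e)$ (\cite{CHI}, \cite{LW}) and logarithmic inequalities pass to products,
\[
Y(\bS^2\times\R^{n-2})\ge(2/e)^{2/n}\,Y(\bS^n).
\]
For $n=4$ the factor exceeds $0.85$; compare with $0.68$ in \cite{PR}.

We return to scalar curvature. If $\scal_g\ge0$, then $(S_2)$ forces $Y([g])=Y(\bS^n)$. Carron \cite[Th\'eor\`eme C]{Car} described the complete manifolds with these two properties when $n\ge6$, when $M$ is spin, and when $M$ is locally conformally flat with $n\ne5$. He noted that a generalized positive mass theorem would remove these restrictions. Such a theorem is now available, and we carry this step out.

\begin{theo}\label{C}
Let $(M^n,g)$, $n\ge3$, be complete and noncompact, with $\scal_g\ge0$ and $Y([g])=Y(\bS^n)$. Then $(M,g)$ is conformally diffeomorphic to an open subset of $\bS^n$ whose complement has zero Newtonian capacity.
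\end{theo}

Combined with Theorem \ref{A} and with an equality case from its proof, this gives our last result.

\begin{theo}\label{D}
Let $(M^n,g)$, $n\ge3$, be complete with $\scal_g\ge0$.
\begin{enumerate}[i)]
\item If $(S_p)$ holds for some $p\in[1,2)$, then $(M,g)$ is isometric to $\R^n$.
\item $(S_2)$ holds if and only if $\scal_g=0$ and $(M,g)$ is conformally diffeomorphic to an open subset of $\bS^n$. In that case $(S_p)$ holds for every $p\in[2,n)$.
\end{enumerate}
\end{theo}

For instance, the two-ended Schwarzschild manifold
\[
\Big(\R^n\setminus\{0\},\ (1+|x|^{2-n})^{\frac4{n-2}}\,\mathrm{eucl}\Big)
\]
satisfies $(S_p)$ exactly for $p\ge2$, and so does $\mathbb H^m\times\bS^m$ with $m\ge2$. Thus, in every dimension $n\ge3$, Ledoux's theorem holds under $\scal\ge0$ if and only if $p<2$. Earlier work relating optimal constants to scalar curvature uses local expansions; see \cite{Dru}, and \cite{Cheng} for the rigidity when $p=1$. We do not classify the examples for $p>2$.

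\section{Proof of Theorem A}

\subsection{The derivative with respect to the exponent}
Fix $1<p<n$ and set $\alpha=p/(n-p)$, so that
\[
p^*/p=1+\alpha,\qquad p^*/\alpha=p(1+1/\alpha)=n.
\]
Let $u,\Lambda\ge0$ be measurable functions on a measure space $(X,\mu)$; one should think of $\Lambda$ as $|du|$. We assume that $b=\operatorname{ess\,sup}u$, $\|u\|_{p^*}$ and $\|\Lambda\|_p$ are positive and finite, and that $\Lambda=0$ almost everywhere on $\{u=0\}$. We call the pair $(u,\Lambda)$ \emph{extremal} if
\begin{equation}\label{ext1}
\frac{\|\varphi'(u)\Lambda\|_p}{\|\Lambda\|_p}\ge\frac{\|\varphi(u)\|_{p^*}}{\|u\|_{p^*}}
\quad\text{for all }\varphi\in C^1[0,b]\text{ with }\varphi(0)=0,
\end{equation}
and
\begin{equation}\label{ext2}
\int_{\{u>b/2\}}(b-u)^{-n}\,d\mu=\infty .
\end{equation}
To such a pair we attach two probability measures and their relative entropy:
\[
\mathbf e=\frac{\Lambda^p\mu}{\|\Lambda\|_p^p},\qquad
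\mathbf m=\frac{u^{p^*}\mu}{\|u\|_{p^*}^{p^*}},\qquad
D(\mathbf e|\mathbf m)=\int\log\frac{d\mathbf e}{d\mathbf m}\,d\mathbf e .
\]
The first variation of \eqref{ext1} at $\varphi(t)=t$ gives $\int\varphi'(u)\,d\mathbf e=\int\varphi(u)u^{-1}d\mathbf m$. Equivalently,
\begin{equation}\label{EL}
\int\chi(u)\,d\mathbf e=\int\!\!\int_0^1\chi(\sigma u)\,d\sigma\,d\mathbf m
\end{equation}
for continuous $\chi$, and hence for every nonnegative Borel function $\chi$.

The \emph{model} is the extremal pair $(U,|U'|)$ given by \eqref{bubble}, on the half-line with the measure $n\omega_nr^{n-1}dr$. Its associated objects carry the index $0$.

\begin{lem}\label{deriv}
Let $(u,\Lambda)$ be extremal, and suppose that $\|\Lambda\|_s$ and $\|u\|_{s^*}$ are finite for some $s\in[1,p)$. Then the left derivative at $s=p$ of
\[
\rho(s)=\log\frac{K(n,s)\,\|\Lambda\|_s}{\|u\|_{s^*}}
\]
equals $p^{-2}\big(D(\mathbf e|\mathbf m)-D(\mathbf e_0|\mathbf m_0)\big)\in(-\infty,+\infty]$.
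\end{lem}

\begin{proof}
Write $\hat e,\hat m$ for the densities with respect to $\mu$. Since $1/s^*=1/s-1/n$, the left derivative of $\log(\|\Lambda\|_s/\|u\|_{s^*})$ is
\[
p^{-2}\Big(\int\log\hat e\,d\mathbf e-\int\log\hat m\,d\mathbf m\Big).
\]
By \eqref{EL}, $\int\log u\,d\mathbf e=\int\log u\,d\mathbf m-1$. So this derivative is $p^{-2}(D(\mathbf e|\math!m)-p^*)$, where $D(\mathbf e|\mathbf m)$ is the relative entropy above. For the model, $\rho$ is smooth and nonnegative near $p$, and $\rho(p)=0$. Hence $\partial_p\log K(n,p)=-p^{-2}(D(\mathbf e_0|\mathbf m_0)-p^*)$.
\end{proof}

\subsection{An entropy inequality}

\begin{prop}\label{key}
Every extremal pair satisfies $D(\mathbf e|\mathbf m)\ge D(\mathbf e_0|\mathbf m_0)$. If equality holds, then almost everywhere on $\{u>0\}$
\[
\Lambda^p=C\,u^{p^*}(Z^{-1}-1),
\]
where $C>0$ is a constant and $Z$ is a positive multiple of $u^\alpha$.
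\end{prop}

\begin{proof}
Let $Z$ be the multiple of $u^\alpha$ for which $\alpha n\int Z\,d\mathbf e=1$, and let $Z_+$ be its essential supremum. For $\lambda>-1/Z_+$ put
\[
H(\lambda)=\int(1+\lambda Z)^{-n}d\mathbf e,\qquad
F(\lambda)=\int(1+\lambda Z)^{-n}d\mathbf m .
\]
In the model, scaling gives
\[
Z_0=(1+r^{p'})^{-1},\qquad H_0=(1+\lambda)^{-1/\alpha},\qquad F_0=H_0^{1+\alpha}.
\]
Moreover $d\mathbf e_0/d\mathbf m_0$ is proportional to $Z_0^{-1}-1=r^{p'}$.

\smallskip\emph{Step 1: a differential inequality.}
Take $\varphi(u)=u(1+\lambda Z)^{-1/\alpha}$ in \eqref{ext1}. Its derivative is $(1+\lambda Z)^{-1-1/\alpha}$, so $F\le H^{1+\alpha}$. The first variation identity, with $\varphi(u)=u(1+\lambda Z)^{-n}$, gives $F=H+\alpha\lambda H'$. For $y=H^{-\alpha}$ this reads $\lambda y'=y-FH^{-1-\alpha}$. Hence
\begin{equation}\label{ode}
y-1\le\lambda y'\le y .
\end{equation}
By the first inequality, $c(\lambda)=(y-1)/\lambda$ is nondecreasing. Our normalization says that $c(0)=y'(0)=1$. Therefore $y\ge1+\lambda$, for both signs of $\lambda$.

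If $Z_+>1$, then $H$, and with it $F$, stays bounded as $\lambda\downarrow-1/Z_+$. This contradicts \eqref{ext2}. So $Z\le1$, and $H\le H_0$ on $(-1,\infty)$.

Expanding in powers of $Z$, one checks that
\[
-\log(1-Z)=\int_0^1\big((1-\sigma Z)^{-n}-1\big)(1-\sigma)^{n-1}\frac{d\sigma}\sigma .
\]
Consequently
\begin{equation}\label{t1}
\int\log(1-Z)\,d\mathbf e\ge\int\log(1-Z_0)\,d\mathbf e_0 .
\end{equation}

\smallskip\emph{Step 2: positive $\lambda$.}
The function $H$ is a decreasing bijection from $(0,\infty)$ onto $(0,1)$. We use $h=H(\lambda)$ as a variable. By \eqref{ode}, both $c$ and $\chi=\lambda/y=\lambda h^\alpha$ are nondecreasing in $\lambda$. Their product is $1-h^\alpha$, and $c\ge1$ is bounded. Set
\[
J=\int_0^1\log c\,dh\ \ge0 .
\]

We have $-dH=\big(\int nZ(1+\lambda Z)^{-n-1}d\mathbf e\big)d\lambda$. Changing variables from $\lambda$ to $\lambda Z$ shows that $\int_0^1\log\lambda\,dh+\int\log Z\,d\mathbf e$ depends only on $n$. Since $\log\lambda=\log(h^{-\alpha}-1)-\log c$, and $c=1$ in the model,
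\begin{equation}\label{t2}
\int\log Z\,d\mathbf e=\int\log Z_0\,d\mathbf e_0+J .
\end{equation}

Next, Chebyshev's inequality for similarly ordered functions and Jensen's inequality give
\[
\frac{\alpha}{1+\alpha}=\int_0^1c\chi\,dh\ge\int_0^1c\,dh\int_0^1\chi\,dh\ge e^J\int_0^1\chi\,dh .
\]
Therefore
\begin{align*}
\int Z^{-1}d\mathbf m=(n-1)\int_0^\infty F\,d\lambda
&\le(n-1)\int_0^\infty H^{1+\alpha}d\lambda\\
&=(n-1)(1+\alpha)\int_0^1\chi\,dh\le(n-1)\alpha\,e^{-J}.
\end{align*}
In the model, $\int Z_0^{-1}d\mathbf m_0=(n-1)\alpha$. Put $R=Z^{-1}-1$. As $J\ge0$, we obtain
\begin{equation}\label{t3}
\int R\,d\mathbf m\le e^{-J}\int R_0\,d\mathbf m_0 .
\end{equation}

\smallskip\emph{Step 3.}
Gibbs' inequality states that
\[
D(\mathbf e|\mathbf m)\ge\int\log R\,d\mathbf e-\log\int R\,d\mathbf m ,
\]
with equality exactly when $\mathbf e$ is proportional to $R\,\mathbf m$. This is the case in the model. By \eqref{t1} and \eqref{t2}, the first term on the right is at least its model value minus $J$. By \eqref{t3}, the second term is at least its model value plus $J$. Both assertions follow.
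\end{proof}

\subsection{End of the proof}
Minimizers need not exist on $X$, so we reduce to a one-dimensional problem in which they do. Fix a compactly supported Lipschitz function $u\ge0$ with $b=\max u>0$, and let $\mu$ be the restriction of the measure to its support.

Choose a Lebesgue null Borel set $E\subset[0,b]$ that contains $0$ and carries the singular part of $u_\#\mu$. Put $\Lambda=|du|\,1_{\{u\notin E\}}$. For every Lipschitz function $\varphi$ on $[0,b]$ with $\varphi(0)=0$, we claim that
\begin{equation}\label{oneD}
\|\varphi(u)\|_{p^*}\le\theta K(n,p)\,\|\varphi'(u)\Lambda\|_p .
\end{equation}
Indeed, take uniformly bounded continuous functions converging to $\varphi'1_{[0,b]\setminus E}$ almost everywhere for $u_\#\mu+dt$. Their primitives $\varphi_j$ converge uniformly to $\varphi$. It suffices to apply the hypothesis to $\varphi_j(u)$.

Now adjoin to the space a copy of $[0,b]$ with the measure $\eta\,dt$. On it, set $u(t)=t$ and $\Lambda=\eta^{-\gamma}$, where $1/n<\gamma<1/q$ is fixed. On this interval H\"older's inequality gives
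\[
\|\varphi\|_{p^*}\le b^{1-1/n}\eta^{\gamma-1/n}\,\|\varphi'\Lambda\|_p .
\]
As $p^*\ge p$, inequality \eqref{oneD} holds on the enlarged space when $\eta$ is small. On that space define
\[
S(s)=\inf_\varphi\frac{\|\varphi'(u)\Lambda\|_s}{\|\varphi(u)\|_{s^*}},\qquad
\ell(s)=\log\big(K(n,s)S(s)\big),
\]
the infimum being over nonzero Lipschitz functions $\varphi$ with $\varphi(0)=0$. Then $\ell(p)\ge-\log\theta$. We show that $\ell(p)\le\ell(q)$.

Let $1<s<n$. We have $\|\varphi'(u)\Lambda\|_s^s=\int_0^b|\varphi'|^sw_s\,dt$, with $w_s$ integrable and bounded below by a positive constant. The corresponding weighted Sobolev space embeds compactly in $C[0,b]$, so the quotient has a minimizer $\varphi$ in it. We may take $\varphi$ nondecreasing. The Euler--Lagrange equation is
\[
w_s(t)\,\varphi'(t)^{s-1}=C\int_{\{u>t\}}\varphi(u)^{s^*-1}d\mu .
\]
Thus $\varphi$ is Lipschitz and strictly increasing. The pair $(\varphi(u),\varphi'(u)\Lambda)$ is extremal for the exponent $s$: condition \eqref{ext1} follows from minimality, and \eqref{ext2} holds on the adjoined interval because $n>1$. Both functions are bounded and the measure is finite. Lemma \ref{deriv} and Proposition \ref{key} therefore give
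\begin{equation}\label{dini}
\limsup_{\delta\downarrow0}\frac{\ell(s-\delta)-\ell(s)}{\delta}\le0 .
\end{equation}

For $1\le s<t<n$, applying the definition of $S(s)$ to $|\varphi|^{t^*/s^*}$ and using H\"older's inequality gives $S(s)\le(t^*/s^*)S(t)$. Hence $\ell$ is lower semicontinuous from the right.

Given $\ve>0$, the set of $s\in[p,q]$ with $\ell(s)\le\ell(q)+\ve(q-s)$ therefore contains its infimum. By \eqref{dini}, this infimum is $p$. Thus $\ell(q)\ge\ell(p)\ge-\log\theta$. Taking $\varphi(t)=t$, we get, with norms computed on $X$,
\[
\|u\|_{q^*}\le\theta K(n,q)\big(\|du\|_q^q+b\,\eta^{1-\gamma q}\big)^{1/q}.
\]
Let $\eta\to0$. For a function $f$ of arbitrary sign, take $u=|f|$. \qed

\section{Proof of Theorem B}

\subsection{An inequality on the line}
The next lemma is proved by monotone transport, in the spirit of \cite{CNV}.

\begin{lem}\label{line}
Let $n\ge3$, and let $w$ be a positive integrable $C^1$ function on $\R$. Then
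\[
\int_\R w^{1-\frac2n}\exp\Big(\frac2n\frac{w'}w\Big)ds\ \ge\ e\,\Gamma\Big(\frac n2-1\Big)\left(\frac{\int_\R w\,ds}{\Gamma(n/2)}\right)^{1-\frac2n}.
\]
\end{lem}

\begin{proof}
Put $\beta=2/n$ and $w_0(s)=\exp(s/\beta-e^s)$. By homogeneity we may assume $\int w=\int w_0=\Gamma(n/2)$. Let $T$ be the increasing diffeomorphism of $\R$ with $w=w_0(T)T'$, and let $y=e^{1-T}$.

Apply $e^x\ge y(1+x-\log y)$ with $x=\beta(w'/w-\log w)$. Since $y'=-yT'$ and $\beta\log w=T-\beta e^T+\beta\log T'$, we find
\begin{align*}
w^{1-\beta}e^{\beta w'/w}&\ge\beta(wy)'+\beta wy\,(e^T+T'-\log T')\\
&\ge\beta(wy)'+\beta wy\,(e^T+1).
\end{align*}
The function $wy=w_0(T)e^{1-T}T'$ is integrable. So it tends to $0$ along suitable sequences going to $\pm\infty$. Integrating between them gives the lower bound
\[
\beta\int_\R w_0\,e^{1-s}(e^s+1)\,ds=\beta e\big(\Gamma(\tfrac n2)+\Gamma(\tfrac n2-1)\big)=e\,\Gamma(\tfrac n2-1).\qedhere
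\]
\end{proof}

\subsection{A family of test functions}
Write $\nu=\nu(g,V)$. Optimizing over $\tau$ gives, for $\|f\|_2=1$,
\begin{equation}\label{LS}
\cF(f)\ge2\pi en\,e^{2\nu/n}\exp\Big(\frac2n\int_Mf^2\log f^2\Big).
\end{equation}
Let $u\in C_0^\infty(M)$ be nonzero. Set $\phi=|u|^{-2/(n-2)}$ and $f_t=e^{-t\phi/2}$ for $t>0$, with $f_t=0$ where $u=0$. Let $P(t)=\int_Mf_t^2$. Then
\[
\cF(f_t)=\int_{\{u\ne0\}}(t^2|d\phi|^2+V)\,e^{-t\phi}.
\]
Since $\phi^{-n}|d\phi|^2=4(n-2)^{-2}|du|^2$, integration in $t$ yields two exact identities:
\begin{equation}\label{super}
\begin{split}
\int_0^\infty P(t)\,t^{n-1}dt&=\Gamma(n)\int_M|u|^{2^*},\\
\int_0^\infty\cF(f_t)\,t^{n-3}dt&=\frac{\Gamma(n-2)}{a_n}\int_M\big(|du|^2+a_nVu^2\big).
\end{split}
\end{equation}
Inequality \eqref{LS}, applied to $f_t/\sqrt{P(t)}$, reads
\[
\cF(f_t)\ge2\pi en\,e^{2\nu/n}\,P^{1-\frac2n}\exp\Big(\frac2n\frac{tP'}P\Big).
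\]
Put $t=e^s$ and $w(s)=t^nP(t)$, so that $w'/w=n+tP'/P$. By Lemma \ref{line},
\begin{align*}
\int_0^\infty\cF(f_t)\,t^{n-3}dt
&\ge\frac{2\pi n}{e}\,e^{2\nu/n}\int_\R w^{1-\frac2n}e^{\frac2n\frac{w'}{w}}ds\\
&\ge2\pi n\,e^{2\nu/n}\,\Gamma\Big(\frac n2-1\Big)\Big(\frac{\Gamma(n)}{\Gamma(n/2)}\Big)^{1-\frac2n}\|u\|_{2^*}^2 .
\end{align*}
By \eqref{super}, this says that
\[
\int_M\big(|du|^2+a_nVu^2\big)\ge e^{2\nu/n}\,\pi n(n-2)\Big(\frac{\Gamma(n/2)}{\Gamma(n)}\Big)^{2/n}\|u\|_{2^*}^2 .
\]
The factor following $e^{2\nu/n}$ is exactly $K(n,2)^{-2}$. This proves the first assertion and \eqref{Ynu}.

\subsection{Products with Euclidean spaces}
Let $M$ be closed and $N=n+k$. For each fixed $\tau$, logarithmic Sobolev inequalities pass to products, so $\nu(M\times\R^k)\ge\nu(g)$. By \eqref{Ynu}, every term of the sequence in Theorem \ref{B} is at least $\nu(g)$.

For the upper bound, fix $\tau>0$ and a smooth function $f=e^{-\psi/2}$ on $M$ with $\|f\|_2=1$. Put $a=n+k/2$. For large $k$, use on $M\times\R^k$ the test function $u=\phi^{-(N-2)/2}$, where
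\[
\phi(x,z)=a+\psi(x)+\frac{|z|^2}{4\tau}.
\]
Set
\[
P_1(t)=\int_Me^{-t\psi},\qquad F_1(t)=\int_M(t^2|d\psi|^2+\scal_g)\,e^{-t\psi}.
\]
Let $\mathbb E$ be the expectation for the probability density proportional to $t^{a-1}e^{-at}$, which has mean $1$ and variance $1/a$. In dimension $N$, the left sides of \eqref{super} are
\[
I_0=C\,\mathbb E[P_1],\qquad
I_1=C\,\mathbb E\Big[\frac{F_1}{t^2}+\frac{kP_1}{2\tau t}\Big],\qquad
C=(4\pi\tau)^{k/2}\,\Gamma(a)\,a^{-a}.
\]
Expanding at $t=1$, we get $I_0=C(1+o(1))$ and
\[
\frac{I_1}{I_0}=\frac k{2\tau}\Big(1+\frac2k\big(1+\tau F_1(1)-P_1'(1)\big)+o(1/k)\Big).
\]
Here $F_1(1)=\cF(f)$ and $P_1'(1)=\int f^2\log f^2$. By \eqref{super} and the value of $K(N,2)$,
\[
\Big(\frac{Y(M\times\R^k)}{Y(\bS^N)}\Big)^{N/2}\le\Big(\frac{N-2}{4\pi N}\Big)^{N/2}\frac{I_0}{\Gamma(N/2)}\Big(\frac{I_1}{I_0}\Big)^{N/2}.
\]
By Stirling's formula, the right side tends to
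\[
(4\pi\tau)^{-n/2}\exp\Big(\tau\cF(f)-\int_M f^2\log f^2-n\Big).
\]
It remains to take the infimum over $f$ and $\tau$. \qed

\section{Proof of Theorem C}

\subsection{Known results}
Let $L=-\Delta+a_n\scal_g$. Since $Y([g])>0$ and $M$ is noncompact, $L$ has a minimal positive Green function $G_x$. We use four facts.

\begin{enumerate}[(a)]
\item (\cite{Au2}, \cite{Sch}, \cite{LP}; see \cite[\S4]{Car} for noncompact $M$.) Suppose $Y([g])=Y(\bS^n)$. If $n\ge6$, then $g$ is locally conformally flat. If $n\le5$ or $g$ is locally conformally flat, then in conformal normal coordinates, with conformal factor $1$ at $x$,
\[
G_x=c_nr^{2-n}+A(x)+O(r),\qquad\text{and}\quad A(x)\le0 .
\]
\item (\cite[Theorem 6.5, Lemma 9.7]{LP}.) Let $n\le5$, and let $v$ be smooth near $x$. Then $(G_x+v)^{4/(n-2)}g$ has an asymptotically flat end at $x$, whose mass is a positive multiple of $A(x)+v(x)$.
\item (\cite{LUY2}, \cite{LLU}, \cite{Zhu}.) In a complete manifold with $\scal\ge0$ and dimension $3\le n\le7$, an asymptotically flat end has nonnegative mass, whatever the other ends may be.
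\item (\cite{SY}, \cite{CL}, \cite{LUY1}.) A conformal immersion into $\bS^n$ of a complete $n$-manifold with $\scal\ge0$, $n\ge3$, is injective, and the complement of its image has zero Newtonian capacity.
\end{enumerate}

\subsection{Conformal flatness in dimensions 3, 4 and 5}
Fix $x$ and write $G=G_x$. We show that the scalar flat metric $\hat g=G^{4/(n-2)}g$ on $M\setminus\{x\}$ is Ricci flat. The argument is the classical first variation of the mass. As in \cite{Car}, we add a constant to $G$ in order to keep the metric complete.

Let $h$ be a symmetric tensor with compact support $K\subset M\setminus\{x\}$. Put $g_s=g+sh$, and let $L_s$ be its conformal Laplacian. For small $s$ we have $Y([g_s])\ge Y([g])/2$, so $L_s$ has a minimal Green operator $\cG_s$. For $f$ supported in $K$,
\begin{equation}\label{green}
|\cG_sf|\le C\|f\|_\infty\,G,
\end{equation}
with $C$ independent of $s$. Indeed, the Yamabe inequality and interior estimates bound the solutions of the Dirichlet problems on an exhaustion, uniformly on a compact neighbourhood of $K\cup\{x\}$. Outside this neighbourhood $L_s=L$, and the maximum principle applies.

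For $0\le\ve\le1$ define
\[
v_{s,\ve}=\cG_s\big((L-L_s)(G+\ve)\big),\qquad W=G+\ve+v_{s,\ve}.
\]
By \eqref{green}, $|v_{s,\ve}|\le C|s|G$. So $W\ge\ve$ for small $s$, and $L_sW=\ve a_n\scal_g\ge0$ away from $x$. For $\ve>0$, the metric $W^{4/(n-2)}g_s$ is therefore complete on $M\setminus\{x\}$, with nonnegative scalar curvature. By (b) and (c), $A(x)+\ve+v_{s,\ve}(x)\ge0$. Letting $\ve\to0$ and using (a), we get $v_{s,0}(x)\ge0$.

The Green function of $L_s$ with pole $x$ is $G+v_{s,0}=(1+O(s))G$. Set $\hat h=G^{4/(n-2)}h$. Conformal covariance gives
\begin{align*}
v_{s,0}(x)&=-\int_KG\,L_sG\,d\!\vol_{g_s}+O(s^2)\\
&=-a_n\int_K\scal_{\hat g+s\hat h}\,d\!\vol_{\hat g+s\hat h}+O(s^2)\\
&=a_ns\int_K\langle\ric_{\hat g},\hat h\rangle\,d\!\vol_{\hat g}+O(s^2).
\end{align*}
Since $s$ can have either sign and $h$ is arbitrary, $\ric_{\hat g}=0$.

If $n=3$, then $\hat g$ is flat. If $n=4$ or $5$, fix $y\in M$ and take $x,x'\ne y$. The Ricci flat metrics associated with $x$ and $x'$ both have zero Cotton tensor. The conformal transformation law of that tensor shows that the Weyl tensor at $y$ vanishes when contracted with $\nabla\log(G_x/G_{x'})(y)$. Keep $x'$ fixed and let $x$ approach $y$ from a direction $\xi$. After normalization, this gradient tends to $\xi$. So the Weyl tensor vanishes at $y$. In all cases $g$ is locally conformally flat.

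\subsection{Conclusion}
We now know that $g$ is locally conformally flat, whatever the dimension. By (d), the developing map identifies the universal cover $\widetilde M$ with an open subset of $\bS^n$ whose complement has zero capacity. The minimal Green function $\widetilde G$ of $\widetilde M$ is then, up to the conformal factor, that of the sphere. In particular its constant term is zero.

Suppose that $\gamma$ is a nontrivial deck transformation, and let $\tilde x$ lie above $x$. By the maximum principle, the lift of $G_x$ dominates $\widetilde G_{\tilde x}+\widetilde G_{\gamma\tilde x}$. This gives $A(x)>0$, contradicting (a). Hence $M=\widetilde M$. \qed

\section{Proof of Theorem D}

Since $M$ is complete, an inequality $(S_s)$ extends to every bounded locally Lipschitz function $f$ such that $\vol\{|f|>\delta\}<\infty$ for all $\delta>0$. To see this, apply it to $(|f|-\delta)_+$, which lies in $W^{1,s}$ when $\|df\|_s<\infty$, and let $\delta\to0$.

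\subsection{The exponent $2$}
A scalar flat metric conformal to an open subset of $\bS^n$ satisfies $(S_2)$, by conformal invariance. It then satisfies $(S_p)$ for all $p\in[2,n)$, by Theorem \ref{A}.

Conversely, assume $(S_2)$. Then $M$ is noncompact and $Y([g])=Y(\bS^n)$. By Theorem \ref{C}, we can write
\[
(M,g)=\big(\Omega,\ w^{4/(n-2)}g_{\bS^n}\big),
\]
where $\bS^n\setminus\Omega$ has zero capacity. The function $w$ is a positive supersolution of the conformal Laplacian of the sphere on $\Omega$, so it extends as a supersolution across this complement. In particular, $w$ is integrable on $\bS^n$ and bounded below by a positive constant.

Let $v>0$ be any minimizer of the Yamabe functional of $\bS^n$, and put $u=v/w$. This function is smooth and bounded on $M$. As $C_0^\infty(\Omega)$ is dense in $H^1(\bS^n)$, conformal invariance gives
\[
\int_M\big(|du|^2+a_n\scal_gu^2\big)=K(n,2)^{-2}\,\|u\|_{2^*}^2<\infty .
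\]
Comparing with $(S_2)$, we find that $\scal_g=0$ and that $u$ achieves equality in $(S_2)$. This proves ii). Note also that $-\Delta u=k\,u^{2^*-1}$ for a constant $k>0$.

\subsection{Exponents smaller than $2$}
Assume $(S_p)$ for some $p<2$. By Theorem \ref{A}, $(S_s)$ holds for all $s\in[p,2]$, so the previous subsection applies.

Fix $x\in M$ and let $v$ concentrate at $x$. After rescaling, $u$ converges locally in $C^2$ to a multiple of the Euclidean extremal. Since $w$ is bounded below, $u$ attains its maximum at a point $o$ close to $x$, and this maximum is nondegenerate. The pair $(u,|du|)$ is extremal for the exponent $2$: condition \eqref{ext1} follows from the equality in $(S_2)$, and \eqref{ext2} from the smoothness of $u$ at $o$.

We check the integrability required in Lemma \ref{deriv}. We have
\[
\int_Mu^{2^*-1}=\int_{\bS^n}v^{2^*-1}w<\infty .
\]
So \eqref{EL} gives $\int_{\{u<t\}}|du|^2\le Ct$. Applying $(S_2)$ to $\min(u,t)$, as Carron does for the Green function, we get $\vol\{u\ge t\}\le Ct^{-n/(n-2)}$. H\"older's inequality on the sets $\{t/2\le u<t\}$ then shows that $|du|\in L^s$ and $u\in L^{s^*}$ for $n/(n-1)<s\le2$.

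The function $\rho(s)$ of Lemma \ref{deriv} is nonnegative for $s\le2$ close to $2$, and it vanishes at $s=2$. Its left derivative there is thus at most $0$. Hence equality holds in Proposition \ref{key}:
\[
|du|^2=C\,u^{2^*}(Z^{-1}-1),
\]
where $Z$ is a multiple of $u^{2/(n-2)}$. Evaluating at $o$ gives $Z(o)=1$. The smooth function $R=Z^{-1}-1$ therefore satisfies
\[
u=u(o)\,(1+R)^{-\frac{n-2}2},\qquad |dR|^2=4\beta R
\]
for some constant $\beta>0$. Its minimum at $o$ is nondegenerate, so $R=\beta r^2$ near $o$, where $r=d(o,\cdot)$.

The equation $-\Delta u=k\,u^{2^*-1}$ says that $(1+R)\Delta R-\frac n2|dR|^2$ is constant. Its value at $o$ is $2n\beta$. It follows that $\Delta R=2n\beta$, that is, $\Delta r^2=2n$ near $o$. In normal coordinates $\xi$ at $o$,
\[
\Delta r^2=2n-\tfrac23\ric_o(\xi,\xi)+O(|\xi|^3).
\]
So the Ricci tensor vanishes at $o$. Since $o$ can be taken arbitrarily close to any point $x$, the metric $g$ is Ricci flat. By Theorem \ref{ledoux}, $(M,g)$ is isometric to $\R^n$. \qed

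\end{document}
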